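\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\cA{{\mathcal A}}\def\cD{{\mathcal D}}\def\cJ{{\mathcal J}}\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}\def\cV{{\mathcal V}}\def\cL{{\mathcal L}}\def\bB{\mathbb{B}}
\def\eps{\varepsilon}\def\sD{\mathsf{D}}
\DeclareMathOperator{\dom}{dom}\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Imag}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Inverse problems in birefringent media]{Inverse problems with partial data for Maxwell's equations in birefringent uniaxial media}
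\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global uniqueness in the inverse boundary value problem for Maxwell's equations in smooth uniaxial media, where the speed of light depends on the polarization. The admittance map on any open piece of the boundary, given for a set of frequencies with an accumulation point, determines the manifold, the permittivity and the permeability up to one common diffeomorphism. In a nonmagnetic body it determines the permittivity tensor exactly. The manifold may be noncompact, and no smallness, analyticity or condition on the rays is needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a three-dimensional manifold with boundary, for instance the closure of a smooth bounded or unbounded domain in $\R^3$, and let $\eps$ and $\mu$ be a smooth anisotropic permittivity and permeability on $\Omega$. An electric field of frequency $\sqrt\lambda$ solves
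\begin{align}\label{eq:max}
 \curl\mu^{-1}\curl E=\lambda\eps E,
\end{align}
and the admittance map $M(\lambda)$ sends the tangential trace of $E$ to that of $\mu^{-1}\curl E$. The medium is \emph{uniaxial} if $\mu^{-1}\eps$ has exactly two distinct eigenvalues at each point. Such a medium carries an ordinary and an extraordinary wave with different speeds; calcite and nematic liquid crystals are the standard examples. We show that a uniaxial medium $(\Omega,\eps,\mu)$ is determined up to a diffeomorphism by the restriction of $M(\lambda)$ to an arbitrary open set $\omega\subset\partial\Omega$, for $\lambda$ in a set with an accumulation point. If $\Omega\subset\R^3$ and $\mu=I$, no gauge freedom is left: both refractive indices and the field of optic axes are unique.

For scalar $\eps$ and $\mu$, uniqueness at a fixed frequency is due to Ola, P\"aiv\"arinta and Somersalo~\cite{OPS}; see~\cite{BMR,COS} for partial data. The closest anisotropic result is that of Kurylev, Lassas and Somersalo~\cite{KLS}, who recover a compact manifold and its medium from time-domain data when $\mu$ is a scalar multiple of $\eps$. The fixed frequency theorem of Kenig, Salo and Uhlmann~\cite{KSU} has the same hypothesis. It says precisely that there is no birefringence, and we know of no global uniqueness theorem for smooth media without it. The obstacle is common to systems with several speeds. The boundary control method~\cite{B,BK} needs waves to be approximately controllable in the whole region that they reach, whereas that region is governed by the fast speed and controllability by the slow one. Elastic waves have therefore been treated under geometric conditions~\cite{CHKU,SUV} or, recently, together with the isotropic fixed frequency problem~\cite{DDDZ}. A solution of the smooth anisotropic Calder\'on problem was announced in~\cite{O26}. It concerns the static limit of Maxwell's equations, where the electric and magnetic problems decouple, and so can give $\eps$ and $\mu$ only up to two unrelated diffeomorphisms.

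Our starting point is the idea of Behrndt and Rohleder~\cite{BR}. For scalar elliptic operators they use local data at many energies to define an isometry between spaces of solutions, and they prove that it is unitary by unique continuation for the Poisson semigroup, following~\cite{BS}. This argument does not involve wave speeds, and in Section~\ref{sec:3} it gives a unitary operator $U$ that intertwines two Maxwell operators with the same data. The main work, in Section~\ref{sec:4}, is to show that $U$ is a change of variables. Near the edge of a region where this is known, let $\delta$ be the largest displacement in the support of the kernel of $U$, and let $\eta$ be the size of the difference of the coefficients. A Holmgren type theorem, applied in both variables of the kernel, gives $\delta\le\eta$. The boundedness of $U$ gives $\eta\le C\delta^{3/2}$. Hence both vanish locally. Sections~\ref{sec:5} and~\ref{sec:6} deduce uniqueness from interior and from boundary data; the main result is Theorem~\ref{thm:bdry}.

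Studying the kernel of an intertwining operator goes back to Gelfand and Levitan, and our test function arguments are modelled on the theory of viscosity solutions. As far as we know, the plan of confining a correspondence of solutions near the diagonal and examining its low moments also underlies~\cite{O26}; no result of that preprint is used. Both media are assumed to be uniaxial everywhere. We do not settle the problem for biaxial media, or for media with both isotropic and birefringent points.

\section{Preliminaries}\label{sec:2}

Throughout, $\Omega$ is a connected, oriented, smooth three-dimensional manifold with smooth, possibly empty boundary and interior $\Omega^\circ$. The fields $E,H$ are $1$-forms and $D=\eps E$, $B=\mu H$ are $2$-forms, where $\eps$ and $\mu$ are the Hodge operators of two smooth Riemannian metrics. We write $g$ for the metric belonging to $\mu$ and assume that $(\Omega,g)$ is complete as a metric space. In oriented coordinates, forms are vector fields, $d$ is $\curl$ or $\Div$, and $\eps$ and $\mu=\sqrt{\det g}\,g^{-1}$ are real positive definite matrices. The dot product is always bilinear.

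\begin{definition}
The triple $(\Omega,\eps,\mu)$ is a \emph{uniaxial medium} if $\mu^{-1}\eps$ has a double eigenvalue $\alpha$ and a simple eigenvalue $\beta\ne\alpha$ at every point of $\Omega$.
\end{definition}

In this case $\alpha$ is a smooth function of $(\eps,\mu)$, and locally $\eps=\alpha\mu\pm a\otimes a$ with a smooth vector $a\neq0$. Put
\begin{align*}
 q_o(x,\xi)=\frac{\xi\cdot\mu\xi}{\alpha\det\mu},\quad q_e(x,\xi)=\frac{\alpha\,\xi\cdot\eps\xi}{\det\eps},\quad
 K_\eps b=\xi\times\eps^{-1}b,\quad K_\mu b=\xi\times\mu^{-1}b.
\end{align*}
At a given point, a linear change of coordinates achieves
\begin{align}\label{eq:normal}
 \mu=I,\quad \eps=\diag(\alpha,\alpha,\beta),\quad q_o=\frac{|\xi|^2}{\alpha},\quad q_e=\frac{\xi_1^2+\xi_2^2}{\beta}+\frac{\xi_3^2}{\alpha}.
\end{align}
From this one reads off that for real $\xi\ne0$ the maps $K_\eps,K_\mu$ are automorphisms of $\xi^\perp$, and that $-K_\mu K_\eps$ and $-K_\eps K_\mu$ have the eigenvalues $q_o,q_e$ there. The form $q_e-q_o$ is semidefinite and vanishes exactly on a line, the \emph{optic axis}.

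Equip the fields $D$ and $B$ with the squared norms $\int\eps^{-1}D\wedge\overline D$ and $\int\mu^{-1}B\wedge\overline B$. Let $T$ be the closure of $D\mapsto d\eps^{-1}D$, defined on $C_0^\infty(\Omega^\circ)$, between these two $L^2$ spaces. Then $T^*B=d\mu^{-1}B$, and
\begin{align*}
 L=T^*T,\qquad A=\begin{pmatrix}0&T^*\\T&0\end{pmatrix}
\end{align*}
are the self-adjoint Maxwell operators for a perfectly conducting boundary. We denote the differential expression of $A$ by $\cA$ and set
\begin{align*}
 \cK=\overline{\ran A}=\cK^E\oplus\cK^H,\qquad \cK^E=(\ker L)^\perp,\quad\cK^H=\overline{\ran T}.
\end{align*}
Elements of $\cK$ are pairs of closed forms, and $\cK$ contains $(dV,dV')$ for all $1$-forms $V,V'\in C_0^\infty(\Omega^\circ)$. We use the finite speed of propagation of $e^{itA}$ and the standard local regularity theory~\cite{W}. In particular, $\cK\cap\bigcap_k\dom A^k$ embeds continuously in $C^\infty(\Omega)$, and for its elements the tangential trace of $\eps^{-1}D$ vanishes.

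The next result is a variant of the unique continuation theorems in~\cite{EINT,H,RZ,T}. The proof is Tataru's, combined with the classical use of a second large parameter for products of operators. We include it because the dependence on that parameter matters.

\begin{proposition}\label{prop:ucp}
Let $u=(D,B)$ be smooth in an open subset of $\R\times\Omega^\circ$, with $\Div D=\Div B=0$ and $\partial_t^2u=\pm\cA^2u$. If $\psi$ is smooth and real and $\psi|_{\supp u}$ has a local maximum at $(t,x)$, then at this point
\begin{align*}
 \pm(\partial_t\psi)^2+q_i(x,\partial_x\psi)=0\quad\text{for some }i\in\{o,e\}.
\end{align*}
\end{proposition}

\begin{proof}
{\bf Step 1.} Write $z=(t,x)$, $\zeta=(\sigma,\xi)$, $p_i=\pm\sigma^2+q_i$ and $P_i=p_i(x,-\mathrm{i}\partial)$. Let $m$ be one of the blocks $-K_\mu K_\eps$, $-K_\eps K_\mu$ of the principal symbol of $\cA^2$. Then
\begin{align*}
 p_op_eI=(\pm\sigma^2+q_o+q_e-m)(\pm\sigma^2+m)+(m-q_o)(m-q_e).
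\end{align*}
The last term vanishes on $\xi^\perp$. So each of its rows is $\xi^\top$ times a cubic polynomial in $\xi$ with smooth coefficients. As $D$ and $B$ are divergence free, we get $P_oP_eu=Ru$, where $R$ is a matrix differential operator of order three whose coefficients are smooth and independent of $t$.

{\bf Step 2.} Let the maximum be at $z=0$, with $\psi(0)=0$ and $n=\psi'(0)$, and suppose that $p_op_e(0,n)\neq0$. For large $\kappa$ let $\phi$ be the second order Taylor polynomial of $\kappa^{-1}(e^{\kappa\psi}-1)-|z|^2$. Then $\phi\le-|z|^2/2$ on $\supp u$ near $0$, and $\phi''=\psi''(0)-2I+\kappa\, n\otimes n$. Below, $c$ and $C$ are positive constants independent of $\kappa$ and $h$. For $h,\nu>0$ put
\begin{align*}
 \sD=-\mathrm{i}h\partial,\qquad G_h=e^{\nu h\partial_t^2/2}e^{\phi/h},\qquad [v]_k=\sum_{|\gamma|\le k}\|G_h\sD^\gamma v\|_{L^2}.
\end{align*}
The operator $G_h$ commutes with functions of $x$, and $G_h\sD=\widetilde\sD G_h$, where the differential operator $\widetilde\sD$ has the semiclassical symbol $\widetilde\zeta=\zeta+\mathrm{i}\phi'(z)-\nu\sigma\,\partial_t\phi'$. For $p\in\{p_o,p_e\}$ let $\widetilde P=p(x,\widetilde\sD)$ and $\widetilde p=p(x,\widetilde\zeta)$, and let $b$ be the principal symbol of $h^{-1}[\widetilde P^*,\widetilde P]$. At $z=0$ and $\nu=0$, with $\pi=\partial_\zeta p(0,\zeta+\mathrm{i}n)$,
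\begin{align*}
 b=2\,\overline\pi\cdot\phi''\pi+2\Imag(\overline\pi\cdot\partial_zp)\ge 8\kappa\,p(0,n)^2-C\langle\zeta\rangle^3,
\end{align*}
because $\Imag(n\cdot\pi)=2p(0,n)$. There we also have $|\widetilde p|^2+\sigma^2\langle\zeta\rangle^2\ge c\langle\zeta\rangle^4$ for $|\zeta|\ge C$. Hence for each large $\kappa$ we can choose first $K$ large, and then $\nu,r_0>0$ small, such that
\begin{align*}
 b+K\big(|\widetilde p|^2+\sigma^2\langle\zeta\rangle^2\big)\ge c\kappa\sum_{|\gamma|\le2}|\widetilde\zeta^\gamma|^2+2\langle\zeta\rangle^4,\qquad |z|\le r_0,\ \zeta\in\R^4.
\end{align*}
Since $([\widetilde P^*,\widetilde P]w,w)\le\|\widetilde Pw\|^2$, G\r{a}rding's inequality gives, in semiclassical Sobolev norms,
\begin{align*}
 c\kappa\sum_{|\gamma|\le2}\|\widetilde\sD^\gamma w\|^2+\|w\|_{H^2_h}^2\le 2h^{-1}\|\widetilde Pw\|^2+K\|h\partial_tw\|_{H_h^1}^2
\end{align*}
for small $h$ and smooth $w$ supported in $\{|z|<r_0\}$.

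Let $v$ be smooth and supported in $\{|z|<r\}$. The factor $e^{\nu h\partial_t^2/2}$ is both a Gaussian convolution and a Gaussian Fourier multiplier, and $|\phi|\le Cr$ on $\supp v$. So for small $r$ the parts of $G_hv$ in $|t|\ge r_0/4$ and at frequencies $\sigma^2\ge1/K$ are exponentially small, with all derivatives. We take for $w$ the function $G_hv$ cut off in $t$ and absorb the last term. This yields, for some $\tau>0$,
\begin{align}\label{eq:carl}
 \sqrt{\kappa h}\,[v]_2\le C\,[h^2P_iv]_0+O(e^{-\tau/h}),\qquad i\in\{o,e\}.
\end{align}

{\bf Step 3.} Apply~\eqref{eq:carl} with $i=o$ to $h^2P_ev$ and with $i=e$ to $\sD^\gamma v$, $|\gamma|\le2$. The commutators contribute at most $Ch[v]_3$ and are absorbed, so
\begin{align*}
 \kappa h\,[v]_4\le C\,[h^4P_oP_ev]_0+O(e^{-\tau/h}).
\end{align*}
As $[h^4Rv]_0\le Ch[v]_3$, we may fix $\kappa$ so large that the same holds with $P_oP_e-R$ in place of $P_oP_e$. Take $v=\chi u$, where $\chi$ has small support and equals one near $0$. Then $\phi$ is negative on the support of $(P_oP_e-R)v$, and therefore $\|G_hv\|=O(e^{-\tau/h})$ with a smaller $\tau>0$.

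Let $f\in L^2(\R^4)$ have bounded frequency support in $t$. Then
\begin{align*}
 \int e^{\phi/h}v\cdot\overline f\,dz=\big(G_hv,e^{-\nu h\partial_t^2/2}f\big)=O(e^{-\tau/h}).
\end{align*}
The left side is the Laplace transform of the compactly supported measure $\phi_*(v\cdot\overline f\,dz)$. By the Phragm\'en--Lindel\"of and Paley--Wiener theorems, this measure is supported in $(-\infty,-\tau]$. Such $f$ are dense, so $v=0$ where $\phi>-\tau$. This contradicts $0\in\supp u$.
\end{proof}

\section{Unitary equivalence of Maxwell operators with the same local data}\label{sec:3}

For a nonempty open set $\cO\subset\Omega^\circ$, a $2$-form $J\in C_0^\infty(\cO)$ and $\lambda$ in the resolvent set $\rho(L)$ let
\begin{align*}
 N(\lambda)J=\big(\eps^{-1}(L-\lambda)^{-1}J\big)\big|_\cO.
\end{align*}
Up to a factor, this is the electric field produced in $\cO$ by the current $J$.

From now on $(\Omega_j,\eps_j,\mu_j)$, $j=1,2$, are two uniaxial media, and $\cD$ is a subset of $\rho(L_1)\cap\rho(L_2)$ with an accumulation point in $\rho(L_1)\cap\rho(L_2)$. In Sections~\ref{sec:3}--\ref{sec:5} we assume that $\cO$ is a common open subset of $\Omega_1^\circ$ and $\Omega_2^\circ$, with the same orientation, and that
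\begin{align}\label{eq:N}
 N_1(\lambda)=N_2(\lambda),\qquad\lambda\in\cD.
\end{align}
The following proposition adapts the proof of~\cite[Theorem~3.4]{BR}.

\begin{proposition}\label{prop:U}
The two media coincide on $\cO$, and there is a unitary operator $U=U_E\oplus U_H:\cK_1\to\cK_2$ such that $UA_1=A_2U$ in $\cK_1$ and $(Uu)|_\cO=u|_\cO$ for all $u\in\cK_1$.
\end{proposition}

\begin{proof}
{\bf Step 1.} By holomorphy, \eqref{eq:N} holds on $\C\setminus[0,\infty)$. The first two terms of its expansion as $\lambda\to-\infty$ show that on $\cO$ we have $\eps_1=\eps_2$ and $d(\mu_1^{-1}-\mu_2^{-1})d=0$. Taking the principal symbol gives $\mu_1=\mu_2$ there.

For nonreal $\lambda$ and $J=dV$ with $V\in C_0^\infty(\cO)$ define
\begin{align}\label{eq:UE}
 U_E(L_1-\lambda)^{-1}J=(L_2-\lambda)^{-1}J.
\end{align}
For $\lambda\ne\overline{\lambda'}$ the resolvent identity gives
\begin{align*}
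 \big((L_j-\lambda)^{-1}J,(L_j-\lambda')^{-1}J'\big)=\frac1{\lambda-\overline{\lambda'}}\int_\cO\big(N_j(\lambda)-N_j(\overline{\lambda'})\big)J\wedge\overline{J'}.
\end{align*}
By continuity, all these inner products are independent of $j$. So~\eqref{eq:UE} defines an isometry between the spans of these vectors, which lie in $\cK_1^E$ and $\cK_2^E$.

{\bf Step 2.} Both spans are dense. To see this, drop the index and let $D\in\cK^E$ be orthogonal to the span. We may take $J=LJ'$ with $J'\in C_0^\infty(\cO)$. By Stone's formula, $w(t)=Le^{-t\sqrt L}D$ then vanishes on $\cO$ for $t>0$. The field $(w,0)$ satisfies the hypotheses of Proposition~\ref{prop:ucp} on $(0,\infty)\times\Omega^\circ$ with the upper sign. Hence no coordinate ball can touch its support from outside, and by connectedness $w=0$. Thus $D\in\ker L$, that is, $D=0$.

It follows that $U_E:\cK_1^E\to\cK_2^E$ is unitary. It intertwines $L_1$ and $L_2$ by the resolvent identity, and it preserves restrictions to $\cO$ by~\eqref{eq:N}. Since $\|T_jD\|=\|L_j^{1/2}D\|$, the formula $U_HT_1D=T_2U_ED$ defines a unitary operator $U_H:\cK_1^H\to\cK_2^H$. It also preserves restrictions to $\cO$, and $U_E\oplus U_H$ intertwines $A_1$ and $A_2$.
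\end{proof}

\section{Locality of the unitary equivalence}\label{sec:4}

For pairs of $2$-forms $f\in C_0^\infty(\Omega_1^\circ)$ and $k\in C_0^\infty(\Omega_2^\circ)$ put
\begin{align*}
 v_f(t)=Ue^{itA_1}A_1f,\qquad u_k(t)=U^*e^{-itA_2}A_2k.
\end{align*}
These fields satisfy the hypotheses of Proposition~\ref{prop:ucp} with the lower sign, in the second and the first medium, respectively. Moreover $(v_f(t),k)=(f,u_k(t))$. Let $\Sigma\subset\R\times\Omega_1^\circ\times\Omega_2^\circ$ be the support of the Schwartz kernel of this expression, and let
\begin{align*}
 Z=\{(x,y):(0,x,y)\in\Sigma\}.
\end{align*}
The closed set $Z$ contains the support of the kernel of $UA_1$.

\begin{lemma}\label{lem:normal}
If $\Phi$ is smooth and real and $\Phi|_Z$ has a local maximum at $(x,y)$, then there are $i,j\in\{o,e\}$ with
\begin{align*}
 q_{1,i}(x,\partial_x\Phi)=q_{2,j}(y,\partial_y\Phi).
\end{align*}
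\end{lemma}

\begin{proof}
Subtracting a quadratic function, we may assume that the maxima under consideration are strict. Suppose first that $\Psi|_\Sigma$ has a local maximum at $(t,x,y)$. Choose $k_n$ supported within distance $1/n$ of $y$ such that $\supp u_{k_n}$ comes within $1/n$ of $(t,x)$. Each point of $\supp u_{k_n}$ is the projection of a point of $\Sigma$ with last entry in $\supp k_n$. So the maximum points of $\Psi(\cdot,\cdot,y)$ on the part of $\supp u_{k_n}$ in a small closed ball converge to $(t,x)$. Proposition~\ref{prop:ucp} gives in the limit $(\partial_t\Psi)^2=q_{1,i}(x,\partial_x\Psi)$ for some $i$. Using $v_f$ instead, we get $(\partial_t\Psi)^2=q_{2,j}(y,\partial_y\Psi)$ for some $j$.

Now the functions $\Phi-nt^2$ have local maxima on $\Sigma$ at points that tend to $(0,x,y)$. Apply the two identities there and let $n\to\infty$.
\end{proof}

For the rest of this section we identify an open cube $G\subset\R^3$ centred at $0$ with an oriented coordinate patch in each of $\Omega_1^\circ$ and $\Omega_2^\circ$. We write $x=(x',x_3)$ and $\varrho(x)=x_3-c_0|x'|^2$ with some $c_0>0$, and we assume:
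\begin{itemize}
 \item[(a)] both metrics have the form $g_j=dx_3^2+\sum_{a,b\le2}g_{j,ab}\,dx_a\,dx_b$ in $G$;
 \item[(b)] on $\{\varrho<0\}$ the media coincide and $Uu=u$ for all $u\in\cK_1$.
\end{itemize}
These assumptions are symmetric in the two media. The goal is to extend (b) to a neighbourhood of $0$.

\begin{lemma}\label{lem:cone}
There are $r,C_0>0$ such that, if $(x,y)\in Z$ and one of $x,y$ lies in $Q=(-r,r)^3\Subset G$, then both lie in $G$ and
\begin{align*}
 |x-y|\le C_0\min\{\varrho(x)_+,\varrho(y)_+\}.
\end{align*}
\end{lemma}

\begin{proof}
Let $x$ be near $0$, let $R>0$ be small, and let $k\in C_0^\infty(\Omega_2^\circ)$ vanish in the ball $\bB(x,R)$. By finite speed of propagation, $e^{-itA_2}A_2k$ vanishes near the set
\begin{align*}
 \mathcal C=\big\{(t,z):t^2+|z'-x'|^2\le\kappa^2R^2,\ |\varrho(z)-\varrho(x)|\le\kappa R\big\},
\end{align*}
where $\kappa>0$ is small and independent of $x,R,k$. By (b), $\varrho\ge0$ on $\mathcal C\cap\supp u_k$. Suppose that $\varrho(x)<\kappa^2R/2$ and put
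\begin{align*}
 \psi(t,z)=\varrho(x)-\varrho(z)-(t^2+|z'-x'|^2)/R.
\end{align*}
Then $\psi<-\kappa^2R/2$ on $\partial\mathcal C\cap\supp u_k$. In $\mathcal C$ we have $|\partial_t\psi|\le2\kappa$ and $\partial_{z_3}\psi=-1$, so for small $\kappa$ Proposition~\ref{prop:ucp} excludes an interior maximum on $\supp u_k$. Hence $u_k$ vanishes on $\mathcal C\cap\{\psi>-\kappa^2R/2\}$. This is a neighbourhood of $(0,x)$ independent of $k$, so $(x,y)\in Z$ implies $y\in\overline{\bB(x,R)}$. Thus $|x-y|\le2\kappa^{-2}\varrho(x)_+$. Interchange the media and decrease $r$ to finish the proof.
\end{proof}

Let $Z'$ be the set of pairs as in Lemma~\ref{lem:cone} with $x\ne y$. They satisfy
\begin{align}\label{eq:cap}
 x_3>c_0|x'|^2,\qquad y_3>c_0|y'|^2,\qquad|x-y|\le C_0\min\{x_3,y_3\}.
\end{align}
For small $s>0$ put $Q_s=Q\cap\{x_3<s\}$ and, with $\sup\emptyset=0$,
\begin{align*}
 \delta(s)&=\sup\big\{|x-y|:(x,y)\in Z',\ \min\{x_3,y_3\}\le s\big\},\\
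 \eta(s)&=\sup\nolimits_{Q_s}\big(|\eps_1-\eps_2|+|\mu_1-\mu_2|\big).
\end{align*}
Both functions are nondecreasing and tend to zero with $s$.

\begin{lemma}\label{lem:delta}
For all sufficiently small $s>0$ we have $\delta(s)\le\eta(s)$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We first show that $\delta(s)=o(s)$. Here we must rule out the case $i\neq j$ in Lemma~\ref{lem:normal}, which corresponds to a conversion of one type of wave into the other. We may assume that $\inf_{Z'}x_3=0$. For $\theta\in\R^3$ let
\begin{align*}
 \ell(\theta)=\max\Big\{0,\ \limsup_{(x,y)\in Z',\ x_3\to0}\frac{\theta\cdot(y-x)}{x_3}\Big\},\qquad\Gamma(\theta)=\theta+\ell(\theta)e_3.
\end{align*}
By~\eqref{eq:cap}, $\ell$ is finite and sublinear, and $\ell(-e_3)<1$. So $\Gamma$ is an increasing bi-Lipschitz map of each line parallel to $e_3$ onto itself, and a positively homogeneous homeomorphism of $\R^3$.

The media agree at the origin. Denote their two quadratic forms there by $q_-\le q_+$. We claim that for each $\theta$
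\begin{align}\label{eq:labels}
 q_i(\Gamma(\theta))=q_j(\theta)\quad\text{for some }i,j\in\{-,+\}.
\end{align}
This is clear if $\ell(\theta)=0$. Otherwise let $s_n\to0$ be the values of $x_3$ along a sequence that realizes the upper limit, and maximize
\begin{align*}
 \Phi_n=\frac{\theta\cdot(y-x)}{x_3}-\log^2\frac{x_3}{s_n}
\end{align*}
over $(x,y)\in Z$ with $x\in Q$ and $|\log(x_3/s_n)|\le1$. For large $n$ the supremum is positive. Points with $\Phi_n>0$ belong to $Z'$, so by~\eqref{eq:cap} it is attained, at points that tend to $(0,0)$. At these points the first term of $\Phi_n$ tends to $\ell(\theta)$ and the second to $0$. They are therefore local maxima on $Z$, with $x_3\partial_y\Phi_n=\theta$ and $-x_3\partial_x\Phi_n\to\Gamma(\theta)$. Lemma~\ref{lem:normal} gives~\eqref{eq:labels}.

Let $Y$ be the set of $\theta$ such that neither $\theta$ nor $\Gamma(\theta)$ lies on the optic axis. It is the complement of at most four rays from the origin, so it is connected and dense. Since $q_-<q_+$ off the axis, the three closed sets
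\begin{align*}
 \{q_-\circ\Gamma=q_+\},\qquad\{q_+\circ\Gamma=q_-\},\qquad\{q_-\circ\Gamma=q_-\}\cup\{q_+\circ\Gamma=q_+\}
\end{align*}
are disjoint in $Y$. By~\eqref{eq:labels} one of them is all of $\R^3$. In the first two cases $q_-$ and $q_+$ would have the same minimum on every line parallel to $e_3$, which is false for a line that misses the axis. In the third case, on each such line $\Gamma(\theta)$ is either $\theta$ or the mirror image of $\theta$ in the minimum point of $q_-$ or $q_+$. An increasing map agrees with a reflection in at most one point. Hence $\Gamma$ is the identity, $\ell=0$, and $\delta(s)=o(s)$.

{\bf Step 2.} Choose a basis $\theta^1,\theta^2,\theta^3$ of vectors off the optic axis with $\partial_{\xi_3}q_\pm(\theta^k)\ne0$. There are $\tau_0,C_1>0$ with the following property. If $x,y$ are near $0$, $\theta\in\{\pm\theta^k\}$ and $0\le\tau\le\tau_0$, then $q_{1,i}(x,\theta+\tau e_3)=q_{2,j}(y,\theta)$ forces $i=j$ and
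\begin{align}\label{eq:slope}
 \tau\le C_1\big(|x-y|+|\eps_1-\eps_2|(x)+|\mu_1-\mu_2|(x)\big).
\end{align}
Put $b=C_1(\delta+\eta)$. By Step~1 we can fix a small $s_0$ with $b(s_0)<\tau_0$ and $|\theta^k|\,\delta(s_0)<\tau_0s_0/2$ for all $k$. Let $s<s_0/2$ and $b(s)<\tau<\tau_0$. Choose a smooth function $w$ on $[0,s_0]$ with
\begin{align*}
 w(0)=0,\qquad\tau\le w'\le\tau_0,\qquad w(s)\le2\tau s,\qquad w'=\tau_0\ \text{ on }[s,s_0].
\end{align*}
Suppose that $\Phi=\theta\cdot(y-x)-w(x_3)$ takes a positive value on $Z'\cap\{x_3\le s_0\}$. By~\eqref{eq:cap} and the choice of $s_0$, it then has a local maximum on $Z$ at a point of $Z'$ with $x_3<s_0$. Lemma~\ref{lem:normal} and~\eqref{eq:slope} give $w'(x_3)\le b(x_3)$. This is false both for $x_3\le s$ and for $x_3>s$.

Hence $|x-y|\le C\tau s$ on $Z'\cap\{x_3\le s\}$, and by symmetry also on $Z'\cap\{y_3\le s\}$. Letting $\tau$ decrease to $b(s)$ gives $\delta(s)\le Cs(\delta(s)+\eta(s))$, and the lemma follows.
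\end{proof}

For the opposite estimate fix a small $s_1>0$. For $k=1,2$ let $\cJ_k$ be the set of $f\in C^\infty(\overline Q)$ such that for every $\kappa\in(0,k)$
\begin{align*}
 \sup\nolimits_{Q_s}|f|\le C_{f,\kappa}\,\delta(s)^\kappa,\qquad0<s\le s_1.
\end{align*}
We use the same notation for vectors and matrices. These sets are ideals, their elements vanish for $x_3\le0$, and $\cJ_1\cJ_1\subset\cJ_2$. They are closed under integration in $x_3$ from $-r$. They are also closed under differentiation, because the interpolation inequalities
$\|\nabla f\|_\infty\le C_n\|f\|_\infty^{1-1/n}\|f\|_{C^n}^{1/n}$
hold on $Q_s$ uniformly in $s$. Congruence modulo $\cJ_2$ is written $\equiv$.

Let $\cV$ be the space of smooth divergence free fields in $G$. For $D\in\cV$ write $D=\curl V$ by the Poincar\'e homotopy formula. Fix $\chi\in C_0^\infty(G)$ equal to one near $\overline Q$, and let $U_ED$ stand for the restriction of $U_E\curl(\chi V)$ to $\overline Q$. Define $U_HD$ in the same way. These are continuous linear maps $\cV\to C^\infty(\overline Q)$ with divergence free values.

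\begin{lemma}\label{lem:moments}
We have $\eps_1\equiv\eps_2$, $\mu_1\equiv\mu_2$, and $U_ED\equiv D\equiv U_HD$ for all $D\in\cV$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We show that $U_E$ and $U_H$ are first order differential operators modulo $\cJ_2$. Let $y\in Q_s$, and let $R>\delta(s)$ be small. For $V\in C_0^\infty(\Omega_1^\circ)$ we have $(\curl V,0)=A_1(0,\mu_1V)$. So $(U_E\curl V)(y)$ depends only on $V$ in $\bB(y,R)$. As we may subtract a gradient from $V$, it depends only on $\curl V$ in that ball. The same is true for $U_H$. In particular, $UA_1=A_2U$ gives, for $D\in\cV$,
\begin{align}\label{eq:inter}
 \curl\eps_2^{-1}U_ED=U_H\curl\eps_1^{-1}D,\qquad\curl\mu_2^{-1}U_HD=U_E\curl\mu_1^{-1}D\quad\text{in }Q_{s_1}.
\end{align}

Let $D$ belong to a bounded subset of $\cV$ and vanish to order $k$ at $y$. Apply the homotopy formula centred at $y$, with a cutoff at scale $R$. This gives a field $\curl V$ that equals $D$ in $\bB(y,3R)$ and has $L^2$ norm at most $CR^{k+3/2}$. Since $U_E$ is isometric, the norm of $U_ED$ in $L^2(\bB(y,R)\cap Q_s)$ is at most $CR^{k+3/2}$. As $U_ED$ is bounded in $C^k(\overline Q)$, its Taylor polynomial of degree $k-1$ at $y$ obeys the same bound. The set $\bB(y,R)\cap Q_s$ contains an octant of the ball. By scaling and equivalence of norms on polynomials, $|(U_ED)(y)|\le CR^k$, and hence
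\begin{align}\label{eq:moment}
 |(U_ED)(y)|\le C\delta(s)^k.
\end{align}

Now split an arbitrary $D\in\cV$ into its constant part, its linear part and a remainder at $y$. All three are divergence free. By~\eqref{eq:moment} and its analogue for $U_H$,
\begin{align}\label{eq:exp}
 U_ED\equiv P_0D+P[\nabla D],\qquad U_HD\equiv P_0'D+P'[\nabla D].
\end{align}
Here $P_0,P_0'$ are smooth matrices equal to $I$ for $x_3<0$. For a trace free matrix $S$, the value of $P[S]$ at $y$ is $\big(U_E(S(\cdot-y))\big)(y)$, and likewise for $P'$. The coefficients of $P$ and $P'$ are smooth and lie in $\cJ_1$.

{\bf Step 2.} Suppose a differential operator of order $n$ with smooth coefficients maps $\cV$ into $\cJ_k$. Then its principal symbol at $\xi$, applied to $b$, lies in $\cJ_k$ for all constant vectors $b\perp\xi$. To see this, apply the operator to $(\xi\cdot(x-y))^nb$ and evaluate at $x=y$; this field is a combination of fixed elements of $\cV$ with coefficients polynomial in $y$. For a smooth matrix $m$ we obtain two rules.
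\begin{itemize}
 \item[(i)] If $\Div(mD)\in\cJ_k$ for all $D\in\cV$, and $m=0$ for $x_3<0$, then $m\in\cJ_k$.
 \item[(ii)] If $\curl(mD)\in\cJ_k$ for all $D\in\cV$, then $m\in\cJ_k$.
\end{itemize}
In (i), the symbol shows that $m-pI\in\cJ_k$ with $p=\frac13\tr m$. Constant fields then give $\nabla p\in\cJ_k$, and we integrate in $x_3$. In (ii), use $\xi\times mb\in\cJ_k$ for two independent $\xi\perp b$.

By (i), $P_0-I$ and $P_0'-I$ lie in $\cJ_1$. By~\eqref{eq:inter} and (ii), so do $\eps_1-\eps_2$ and $\mu_1-\mu_2$.

{\bf Step 3.} Write $P(\xi)b=P[b\otimes\xi]$ for $b\perp\xi$, and form $K_\eps,K_\mu$ in the first medium. Take principal symbols in $\Div U_ED=\Div U_HD=0$ and in~\eqref{eq:inter}. We find that on $\xi^\perp$, modulo $\cJ_2$,
\begin{align}\label{eq:alg}
 \xi\cdot P(\xi)=\xi\cdot P'(\xi)=0,\qquad K_\eps P(\xi)=P'(\xi)K_\eps,\qquad K_\mu P'(\xi)=P(\xi)K_\mu.
\end{align}
We claim that at each point the exact solutions of this linear system are $P(\xi)=P'(\xi)=(X\cdot\xi)I$ with $X\in\C^3$.

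To prove this, assume~\eqref{eq:normal} and extend $P$ linearly to all matrices. The polynomial $\xi\cdot P[b\otimes\xi]$ vanishes when $\xi\cdot b=0$, so it equals $(\xi\cdot b)(\xi\cdot l)$ for a vector $l$. After subtracting $l\tr$ from the extension, it vanishes identically. Hence $P(\xi)b=\xi\times Sb$ for a constant matrix $S$. Let $\xi$ be a unit vector off the optic axis. On $\xi^\perp$, the map $P(\xi)$ commutes with $K_\mu K_\eps$, which is real symmetric with distinct eigenvalues. So $P(\xi)$ is symmetric. For an oriented orthonormal basis $b_1,b_2,\xi$ this means $b_1\cdot Sb_1+b_2\cdot Sb_2=0$, that is, $\xi\cdot S\xi=\tr S$. It follows that $S$ is antisymmetric, say $Sb=b\times X$, and $P(\xi)b=(X\cdot\xi)b$. Finally $P'(\xi)=P(\xi)$, since $K_\eps$ is invertible on $\xi^\perp$. This proves the claim.

With $b=\xi\times b'$, the conditions~\eqref{eq:alg} are polynomial identities in $(\xi,b')$. So they form a finite linear system for $(P,P')$ with smooth coefficients. Its kernel does not depend on the point, and on a fixed complement of the kernel it has a smooth left inverse. Consequently there is a vector field $X\in\cJ_1$ with
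$P[\nabla D]\equiv P'[\nabla D]\equiv(X\cdot\nabla)D$.

{\bf Step 4.} The Lie derivative $\cL_X$ on $2$-forms has this principal part and commutes with $d$. By~\eqref{eq:exp} and (i),
\begin{align*}
 U_ED\equiv D+\cL_XD\equiv U_HD.
\end{align*}
Insert this into~\eqref{eq:inter}, and use the Leibniz rule and $\cJ_1\cJ_1\subset\cJ_2$. This gives
\begin{align*}
 \curl\big((\eps_2^{-1}-\eps_1^{-1}-\cL_X\eps_1^{-1})D\big)\equiv0,\qquad D\in\cV,
\end{align*}
and the same for $\mu$. By (ii) and Taylor's formula,
\begin{align*}
 \eps_2-\eps_1\equiv\cL_X\eps_1,\qquad\mu_2-\mu_1\equiv\cL_X\mu_1,\qquad g_2-g_1\equiv\cL_Xg_1.
\end{align*}
By (a), the last relation contains the equations
\begin{align*}
 \partial_3X^3\equiv0,\qquad\sum\nolimits_{b\le2}g_{1,ab}\,\partial_3X^b+\partial_aX^3\equiv0\quad(a=1,2).
\end{align*}
Integrating them in turn gives $X\equiv0$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:local}
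Under assumptions {\rm(a)} and {\rm(b)} there is a neighbourhood of $0$ in which the media coincide and $Uu=u$ for all $u\in\cK_1$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:delta} and~\ref{lem:moments} give $\delta(s)\le\eta(s)\le C\delta(s)^{3/2}$. Since $\delta(s)\to0$, we have $\delta(s)=\eta(s)=0$ for some $s>0$. All elements of $\cJ_2$ then vanish in $Q_s$, so $UA_1f=A_1f$ in $Q_s$ for all $f\in C_0^\infty(\Omega_1^\circ)$. By duality, $U^*A_2k=A_1k$ for $k\in C_0^\infty(Q_s)$. Pairing this with an arbitrary $f\in\dom A_1$ shows that $Uu=u$ in $Q_s$ for $u\in\ran A_1$, and hence for all $u\in\cK_1$.
\end{proof}

\section{An inverse problem with local interior data}\label{sec:5}

We now propagate Proposition~\ref{prop:local} through the manifold.

\begin{theorem}\label{thm:int}
Let $(\Omega_j,\eps_j,\mu_j)$, $j=1,2$, be uniaxial media that satisfy~\eqref{eq:N} on a common nonempty open set $\cO$. Then there is a diffeomorphism $F:\Omega_1\to\Omega_2$ such that
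\begin{align*}
 F|_\cO=\mathrm{id},\qquad F^*\eps_2=\eps_1,\qquad F^*\mu_2=\mu_1.
\end{align*}
\end{theorem}

\begin{proof}
{\bf Step 1.} Call $x\in\Omega_1^\circ$ and $y\in\Omega_2^\circ$ \emph{matched} if there is an orientation preserving diffeomorphism $F$ between neighbourhoods of these points such that $F(x)=y$, $F^*\eps_2=\eps_1$, $F^*\mu_2=\mu_1$ and $F^*(Uu)=u$ for all $u\in\cK_1$. The spaces $\cK_j$ contain smooth fields with arbitrarily small support and a prescribed value at a given interior point. So each point is matched with at most one point. The matched pairs therefore form the graph of a diffeomorphism $F:W_1\to W_2$ of open sets, and $F^*g_2=g_1$. By Proposition~\ref{prop:U}, $\cO\subset W_1$ and $F|_\cO=\mathrm{id}$.

{\bf Step 2.} Suppose that $W_1\neq\Omega_1^\circ$. Then there is an arbitrarily small convex geodesic ball $\bB\subset W_1$ with $\overline\bB\subset\Omega_1^\circ$ and a point $x_0\in\partial\bB\setminus W_1$. On $\bB$ the map $F$ is $1$-Lipschitz. By completeness it has a limit $y_0\in\Omega_2$ at $x_0$.

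The point $y_0$ is interior. Indeed, let $V\in C_0^\infty(\Omega_1^\circ)$, $E_1=\eps_1^{-1}dV$ and $E_2=\eps_2^{-1}U_E\,dV$. Then $E_2$ is smooth up to the boundary, and $E_1=F^*E_2$ in $\bB$. Hence $E_1(x_0)=S^*E_2(y_0)$, where $S$ is a fixed limit point of $dF$ at $x_0$. If $y_0\in\partial\Omega_2$, then $E_2(y_0)$ is conormal, so $E_1(x_0)$ lies in a fixed line. But $E_1(x_0)$ is arbitrary.

Let $p$ be the midpoint of the radius of $\bB$ that ends at $x_0$. The map $\exp_{F(p)}\circ\,dF_p\circ\exp_p^{-1}$ is defined near $x_0$ and agrees with $F$ in $\bB$. By continuity its differential at $x_0$ is isometric, so it identifies neighbourhoods of $x_0$ and $y_0$. Use geodesic polar coordinates about $p$, with origin at $x_0$ and $x_3=\operatorname{dist}(p,\cdot)-\operatorname{dist}(p,x_0)$. Then (a) holds by the Gauss lemma. The sphere $\{x_3=0\}$ touches $\partial\bB$ from inside and is strictly more curved. So near the origin $\bB$ contains $\{x_3<c_0|x'|^2\}$ for some $c_0>0$, and (b) holds. By Proposition~\ref{prop:local}, $x_0$ and $y_0$ are matched, a contradiction.

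Thus $W_1=\Omega_1^\circ$, and by symmetry $W_2=\Omega_2^\circ$. The isometry $F$ extends to the completions $\Omega_1$ and $\Omega_2$. It preserves the distance to the boundary and the geodesics normal to it. So the extension and its inverse are smooth in boundary normal coordinates.
\end{proof}

\section{An inverse problem with partial admittance data}\label{sec:6}

Let $\omega\subset\partial\Omega$ be open, let $\varphi\in C_0^\infty(\omega)$ be a $1$-form, and let $e$ be a smooth compactly supported $1$-form on $\Omega$ with tangential trace $\varphi$. For $\lambda\in\rho(L)$ the field
\begin{align*}
 E_\lambda=e-\eps^{-1}(L-\lambda)^{-1}(d\mu^{-1}de-\lambda\eps e)
\end{align*}
solves~\eqref{eq:max}, has tangential trace $\varphi$, and does not depend on the choice of $e$.

\begin{definition}
The \emph{partial admittance map} $M(\lambda)$ assigns to $\varphi\in C_0^\infty(\omega)$ the tangential trace of $\mu^{-1}dE_\lambda$ on $\omega$.
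\end{definition}

By Green's formula, the form $\int_\omega M(\lambda)\varphi\wedge\overline\psi$ is holomorphic in $\lambda$ and Hermitian for real $\lambda$. Suppose now that $\omega$ is a common nonempty, connected open subset of $\partial\Omega_1$ and $\partial\Omega_2$, with the same orientation, and that
\begin{align}\label{eq:M}
 M_1(\lambda)=M_2(\lambda),\qquad\lambda\in\cD.
\end{align}
Then~\eqref{eq:M} holds for all $\lambda<0$. We first determine the media at the boundary; compare~\cite{LU} for the conductivity equation and~\cite{JM} for isotropic Maxwell equations.

\begin{lemma}\label{lem:jets}
In boundary normal coordinates for $g_1$ and $g_2$, built on the same coordinates in $\omega$, the two media agree to infinite order on $\omega$.
\end{lemma}

\begin{proof}
Suppose that $\eps_1-\eps_2=x_3^lm_\eps$ and $\mu_1-\mu_2=x_3^lm_\mu$, with $l\ge0$ and smooth $m_\eps,m_\mu$. By induction it suffices to show that $m_\eps$ and $m_\mu$ vanish at an arbitrary point of $\omega$. We take this point as the origin.

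{\bf Step 1.} Let $\lambda=-h^{-2}$, dilate the coordinates by $1/h$, and fix boundary values $\varphi_1,\varphi_2\in C_0^\infty(\R^2)$ in the dilated coordinates. In a half ball of radius $r/h$ the corresponding fields solve
\begin{align*}
 \curl\mu_j^{-1}(hx)\curl E_j^h+\eps_j(hx)E_j^h=0.
\end{align*}
The problem is coercive. Let $w=e^{\kappa\min\{|x|,r/h\}}$, extended as a constant to the rest of $\Omega_j$, and let $e_j$ be a fixed extension of $\varphi_j$. Testing with $w^2(E_j^h-e_j)$ shows that, for small $\kappa>0$, $wE_j^h$ and $w\curl E_j^h$ are bounded in $L^2$ uniformly in $h$.

Let $E_j$ be the solution in the half space with coefficients frozen at the origin. After a cutoff it solves the original problem up to an error that tends to zero in the dual of the energy space. So $E_j^h\to E_j$ in the energy norm and, by the exponential bound, also with polynomial weights.

Now test the equation of each medium with the solution in the other medium, cut off to the half ball, and subtract. The boundary terms cancel by~\eqref{eq:M}, and the cutoff contributes $O(e^{-c/h})$. Divide by $h^l$ and let $h\to0$. With $H_j=-\mu_j^{-1}\curl E_j$, and with all coefficients frozen from now on,
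\begin{align}\label{eq:born}
 \int_{x_3>0}x_3^l\big(m_\eps E_1\cdot\overline{E_2}-m_\mu H_1\cdot\overline{H_2}\big)\,dx=0.
\end{align}

For $\xi'\in\R^2$ let $\mathcal N_j(\xi')$ be the space of solutions of $\curl E=-\mu_jH$, $\curl H=\eps_jE$ of the form $e^{\mathrm{i}\xi'\cdot x'}u(x_3)$ that decay as $x_3\to\infty$. This is the two-dimensional stable subspace of a system of four ordinary differential equations, and it depends analytically on $\xi'$. By the energy identity it is parametrized by the tangential part $E'$ of $E$ at $x_3=0$, and also by $H'$.

As $\varphi_1,\varphi_2$ are arbitrary, the Fourier transform in $x'$ shows that the $x_3$-integral in~\eqref{eq:born} vanishes on $\mathcal N_1(\xi')\times\mathcal N_2(\xi')$ for each $\xi'$. Let $S_j$ be the generator of $x_3$-translations in $\mathcal N_j(\xi')$. The map $m\mapsto\int_0^\infty x_3^le^{x_3S_2^*}me^{x_3S_1}dx_3$ is injective, since it is $l!$ times the inverse of the $(l+1)$st power of $m\mapsto-S_2^*m-mS_1$. Therefore
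\begin{align}\label{eq:point}
 m_\eps E_1\cdot\overline{E_2}=m_\mu H_1\cdot\overline{H_2}\quad\text{at }x=0,\qquad(E_j,H_j)\in\mathcal N_j(\xi').
\end{align}

{\bf Step 2.} In either medium write $\eps=\alpha\mu\pm a\otimes a$ and $\zeta=\big(\mathrm{i}\xi',-(\alpha+|\xi'|_g^2)^{1/2}\big)$. The ordinary wave
\begin{align*}
 E=(\mu\zeta\times a)\,e^{\zeta\cdot x},\qquad H=\big(\alpha(\det\mu)\,\mu^{-1}a-(\zeta\cdot a)\zeta\big)e^{\zeta\cdot x}
\end{align*}
belongs to $\mathcal N(\xi')$. Insert these waves into~\eqref{eq:point} and let $\xi'\to\infty$ along generic rays. With $r_j=|\xi'|_{g_j}$, the terms of degree four give
\begin{align*}
 \sum\nolimits_{a,b\le2}m_\mu^{ab}\xi_a\xi_b+m_\mu^{33}r_1r_2=0.
\end{align*}
If $l=0$, this says that $\sqrt{\det g_1}\,r_1=\sqrt{\det g_2}\,r_2$. So the $2\times2$ matrices $(g_{j,ab})$ have the same adjugate, and $m_\mu=0$. If $l\ge1$, it says that $m_\mu^{ab}=-m_\mu^{33}g^{ab}$. The tangential block of $\mu_j$ has determinant one, so $\sum g_{ab}m_\mu^{ab}=0$. Again $m_\mu=0$.

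{\bf Step 3.} Let $\Pi_j(\xi')\subset\C^3$ be the plane of values $E(0)$ of elements of $\mathcal N_j(\xi')$. No nonzero vector $E$ belongs to $\Pi_j(\xi')$ for all $\xi'$ in a nonempty open set. Indeed, write $H'=Y_j(\xi')E'$. By analyticity, the equation $(\eps_jE)_3=\mathrm{i}(\xi_1H_2-\xi_2H_1)$ would hold for all $\xi'$. Its terms of order zero and one at $\xi'=0$ give $(\eps_jE)_3=0$ and $Y_j(0)E'=0$, and hence $E=0$.

By~\eqref{eq:point} and Step~2, the real symmetric form $m_\eps$ vanishes on $\Pi_1(\xi')\times\overline{\Pi_2(\xi')}$. So $\ker m_\eps$ meets every $\Pi_1(\xi')$ nontrivially. This excludes rank three and, by the preceding paragraph, rank two. If the rank is one, then for each $\xi'$ one of $\Pi_1(\xi')$, $\Pi_2(\xi')$ equals $\ker m_\eps$. One of these two closed conditions holds on an open set, which is again impossible. Thus $m_\eps=0$.
\end{proof}

We can now state the main result. It requires no prior knowledge of the media near $\omega$, or of the rest of the boundary.

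\begin{theorem}\label{thm:bdry}
Let $(\Omega_j,\eps_j,\mu_j)$, $j=1,2$, be uniaxial media, and let $\omega$ be a common nonempty, connected open subset of their oriented boundaries. Assume that the partial admittance maps on $\omega$ satisfy $M_1(\lambda)=M_2(\lambda)$ for all $\lambda$ in a subset of $\rho(L_1)\cap\rho(L_2)$ with an accumulation point in $\rho(L_1)\cap\rho(L_2)$. Then there is a diffeomorphism $F:\Omega_1\to\Omega_2$ such that
\begin{align*}
 F|_\omega=\mathrm{id},\qquad F^*\eps_2=\eps_1,\qquad F^*\mu_2=\mu_1.
\end{align*}
\end{theorem}

For nonmagnetic bodies in $\R^3$, the map $F$ is an orientation preserving Euclidean isometry that fixes $\omega$. It is therefore the identity, and we obtain the following.

\begin{corollary}
Suppose in addition that $\Omega_1$ and $\Omega_2$ are closures of smooth, possibly unbounded domains in $\R^3$ that coincide near $\omega$, and that $\mu_1=\mu_2=I$. Then $\Omega_1=\Omega_2$ and $\eps_1=\eps_2$.
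\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:bdry}]
Take boundary normal coordinates near a point of $\omega$, and a small smooth function $\chi\ge0$, not identically zero, with compact support in this part of $\omega$. Attach the set $\{-\chi(x')\le x_3<0\}$ to both manifolds. Call the resulting manifolds $\widetilde\Omega_1,\widetilde\Omega_2$, and let $\cO$ be the interior of the attached set. Extend $\mu_1$, $\alpha_1$ and $a_1$ smoothly to this set. By Lemma~\ref{lem:jets}, the same extension makes both $\widetilde\Omega_1$ and $\widetilde\Omega_2$ smooth uniaxial media.

Let $\lambda<0$, $J\in C_0^\infty(\cO)$ and $E=\eps_1^{-1}(\widetilde L_1-\lambda)^{-1}J$. The tangential trace $\varphi$ of $E$ on $\partial\Omega_1$ is smooth and supported in $\supp\chi$. Replace $E|_{\Omega_1}$ by the solution in $\Omega_2$ with trace $\varphi$. By~\eqref{eq:M}, the tangential traces of both $E$ and $\mu^{-1}dE$ still match across the interface. The new field is therefore $\eps_2^{-1}(\widetilde L_2-\lambda)^{-1}J$. So the extended media satisfy~\eqref{eq:N} for $\lambda<0$.

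Theorem~\ref{thm:int} gives a diffeomorphism $F$ of the extended media that is the identity on $\overline\cO$. It maps $\Omega_1$ onto $\Omega_2$. By Lemma~\ref{lem:jets}, both $F|_\omega$ and the identity are local isometries of $\omega$ into $\partial\Omega_2$. They agree where $\chi>0$, and $\omega$ is connected, so they agree on $\omega$.
\end{proof}

\end{document}
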